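# The Kechris–Pestov–Todorcevic correspondence for convex classes, Euclidean simplices, and the unique ergodicity problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the Kechris–Pestov–Todorcevic theorem for classes of finite structures that are closed under convex combinations. For these classes the Ramsey hypothesis is equivalent to the extension property for partial automorphisms, to an approximate averaging condition and, in the bounded case, to amenability. We also compute the universal minimal flow. It follows that ordered Euclidean simplices form a Ramsey class, which answers a question of Kechris–Pestov–Todorcevic and Nguyen Van Thé. It also follows that an amenable Polish group with metrizable universal minimal flow need not be uniquely ergodic, which answers a question of Angel, Kechris and Lyons.

## 1. Introduction

Write $C\to(B)^A_r$ if for every $r$-colouring of the embeddings $A\to C$ there is an embedding $e:B\to C$ such that $e\circ\mathrm{Emb}(A,B)$ is monochromatic. A class is *Ramsey* if it contains such a $C$ for all of its members $A,B$ and all $r$. It has *EPPA* if each member $A$ embeds in a member whose automorphisms extend all partial automorphisms of $A$. We write $\mathcal K^<$ for the class of all linearly ordered members of $\mathcal K$, and $\mathrm{LO}(F)$ for the space of linear orders on $F$.

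### Previous results

Kechris, Pestov and Todorcevic proved that the limit of a Fraïssé order class has an extremely amenable automorphism group if and only if the class is Ramsey [KPT, Theorem 4.8]. If $\mathcal K^<$ is such a Ramsey class, with limit $(F,<)$, then every minimal subflow of $\mathrm{LO}(F)$ is the universal minimal flow of $\mathrm{Aut}(F)$ [KPT, Theorem 7.5(i)]. Nguyen Van Thé [N2] and Zucker [Z] extended the correspondence to all closed subgroups of $S_\infty$ with metrizable universal minimal flow. Moore [Mo] characterized amenability by an approximate, convex Ramsey property.

To apply the correspondence one must prove a Ramsey theorem. The main general tool is the local-finiteness criterion of Hubička and Nešetřil [HN]. The Ramsey hypothesis cannot in general be replaced by EPPA or amenability: Brenner, Hubička, Jahel and Nešetřil [BHJN] recently found a strong amalgamation class with both properties and no precompact Ramsey expansion. The following two problems remained open.

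**Euclidean spaces.** Section 11(B) of [KPT] asks for a Ramsey theorem behind the extreme amenability of the unitary and isometry groups of Hilbert space. Nguyen Van Thé [N1] asked whether the finite ordered affinely independent Euclidean metric spaces form a Ramsey class. Even the existence of a precompact Ramsey expansion was open [HK, Question 8.4], as was EPPA [Hu]. The theorems of Frankl–Rödl [FR] and Matoušek–Rödl [MR], and the recent classification of Euclidean Ramsey sets [OA], concern colourings of points only.

**Unique ergodicity.** Angel, Kechris and Lyons [AKL] asked whether every minimal flow of an amenable Polish group with metrizable universal minimal flow has a unique invariant probability measure. They proved this in many cases. Jahel and Tsankov [JT] proved a general positive result for flows of linear orders on $\omega$-categorical structures.

### New results

A **convex class** $\Phi$ assigns a nonempty convex set $\Phi(V)\subseteq\mathbb R^{d(V)}$ to each finite nonempty set $V$. It assigns an affine map $f^*:\Phi(V)\to\Phi(U)$ to each map $f:U\to V$, injective or not. We require:

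- **(C1)** $\mathrm{id}^*=\mathrm{id}$ and $(fg)^*=g^*f^*$.
- **(C2)** The affine hulls of the sets $\Phi(V)$, and the maps $f^*$, are defined over $\mathbb Q$.
- **(C3)** The restriction map $\Phi(U\sqcup V)\to\Phi(U)\times\Phi(V)$ is onto.

Examples are the pseudometrics on $V$, the squared Euclidean pseudometrics on $V$, the Gram matrices indexed by $V$, and the probability laws on $\Omega^V$ for a fixed finite set $\Omega$.

A *configuration* is a pair $(V,x)$ with $x\in\Phi(V)$. An *embedding* $(U,x)\to(V,y)$ is an injection $f$ with $f^*y=x$. A configuration is *nondegenerate* if $x$ lies in the relative interior $\Phi^\circ(V)$. Let $\mathcal K_{\mathbb R}$ be the class of nondegenerate configurations, and let $\mathcal K$ consist of those with $x$ rational. We regard $\mathcal K$ as a class of relational structures, with one $n$-ary symbol for each rational point of $\Phi^\circ([n])$.

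Let $\Pi(x)$ be the set of partial automorphisms $p:U_p\to V$ of $(V,x)$, where $\emptyset\ne U_p\subseteq V$. A random map $f$ with domain $V$, or its law, is *$x$-stationary* if $f\circ p$ and $f|_{U_p}$ have the same law for every $p\in\Pi(x)$. Put
$$L(x)=\{\mathbb E\,f^*\omega:\ (\Omega,\omega)\text{ is a configuration and }f:V\to\Omega\text{ is $x$-stationary}\}.$$
Call $\Phi$ **balanced** if $x\in\overline{L(x)}$ for every $(V,x)\in\mathcal K$.

**Theorem 1.** *For a convex class $\Phi$ the following are equivalent.*

- *(a) $\mathcal K^<$ is Ramsey.*
- *(b) $\mathcal K^<$ is a Fraïssé class whose limit has an extremely amenable automorphism group.*
- *(c) $\mathcal K$ has EPPA.*
- *(d) $\Phi$ is balanced.*

*These conditions imply the following one, and are equivalent to it if every $\Phi(V)$ is bounded.*

- *(e) $\mathcal K$ is a Fraïssé class whose limit $F$ has an amenable automorphism group.*

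*If (a)–(d) hold, then $\mathcal K_{\mathbb R}^<$ is Ramsey and $\mathcal K_{\mathbb R}$ has EPPA. Moreover, the universal minimal flow of $\mathrm{Aut}(F)$ is $\prod_t\mathrm{LO}(F_t)$, where the $F_t$ are the orbits of $\mathrm{Aut}(F)$ on $F$.*

The equivalence (a)⇔(b) is the KPT theorem. The equivalences with (c), (d) and (e) are new. Condition (d) can be checked using compact groups, and this settles both problems above.

**Theorem 2.**

1. *The finite ordered affinely independent Euclidean metric spaces form a Ramsey class. So do the finite ordered linearly independent subsets of the unit sphere of $\ell_2$. Both statements remain true if distances are restricted to any dense subset of $(0,\infty)$. The two unordered classes, with unrestricted distances, have EPPA.*
2. *Let $F$ be the Fraïssé limit of the affinely independent Euclidean metric spaces with rational squared distances. The Polish group $\mathrm{Aut}(F)$ is amenable and its universal minimal flow is $\mathrm{LO}(F)$. This flow carries continuum many ergodic invariant probability measures.*

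In Section 7 we also deduce the extreme amenability of the unitary and isometry groups of Hilbert space, in the way requested in [KPT].

Finally, we characterize amenability by an exact Ramsey property. Let $M$ be countable and let $H\le\mathrm{Sym}(M)$ be closed and oligomorphic. Let $\Phi_H(V)$ be the simplex of probability laws on the finite orbit set $M^V/H$, with $g^*$ induced by $f\mapsto f\circ g$. This is a convex class.

**Theorem 3.** *$H$ is amenable if and only if the class $\mathcal K^<$ associated with $\Phi_H$ is Ramsey.*

Nondegeneracy matters, since three collinear points are not Ramsey [EGM]. We do not settle the homogeneous dual Ramsey conjecture of [KST], which involves degenerate laws. The structure in Theorem 2(2) is not $\omega$-categorical.

**Method.** The core is a Ramsey theorem for strictly positive probability laws (Section 3). For an invariant random colouring, we show that a monochromatic pattern of positive probability survives certain changes of the underlying law. The permitted size of a change does not depend on that probability, so finitely many changes reach any positive law with the prescribed marginals. The simplest case of this step is akin to Hrushovski's stability lemma for measures [Hr]. We also use the Nešetřil–Rödl partite construction [NR]. The idea of passing from a dense set of simplices to all simplices goes back to [FR].

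## 2. Preliminaries

We use three standard facts about finite-dimensional convex sets [Ro, §6]:

- An affine map sends the relative interior onto the relative interior of the image.
- A convex set and its closure have the same relative interior.
- A proper convex combination of a relative interior point and a point of the closure is a relative interior point.

Rational points are dense in a rational affine space. Hence:

**(R)** *If a finite system of rational affine equations in unknowns $x_i\in\Phi^\circ(V_i)$ has a solution, then it has a rational solution.*

An injection $f$ has a left inverse, so $f^*$ is onto and preserves nondegeneracy. Thus $\mathcal K$ is hereditary. By (C3) and (R), any two members of $\mathcal K$ embed disjointly in a third. So $\mathcal K^<$ has the joint embedding property.

**Lemma 2.1.** *There are points $u_V\in\Phi^\circ(V)$ such that $g^*u_V=u_U$ for every injection $g:U\to V$.*

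*Proof.* Choose $\omega_n\in\Phi^\circ([n])$, and let $a_{n,V}$ be the average of $f^*\omega_n$ over all maps $f:V\to[n]$. Then $g^*a_{n,V}=a_{n,U}$ for injections $g$. The point $a_{|V|,V}$ is interior, because bijections contribute to the average.

Choose positive weights $c_n$ with sum $1$, decreasing so fast that $u_V=\sum_n c_na_{n,V}$ converges for every $V$. This is possible because only the sets $V=[m]$ need to be considered. Each $u_V$ is a proper convex combination of $a_{|V|,V}$ and a point of $\overline{\Phi(V)}$, so it is interior. ∎

For $0<\varepsilon<1$ and $x\in\Phi(V)$, define the *smoothing*
$$x^\varepsilon=(1-\varepsilon)x+\varepsilon u_V.$$
It is always nondegenerate. Smoothing commutes with $g^*$ for injections $g$, so smoothing two configurations by the same $\varepsilon$ does not change the embeddings between them. Every nondegenerate $x$ is the smoothing of a nondegenerate point, for all sufficiently small $\varepsilon$.

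## 3. The Ramsey theorem for positive laws

Fix a finite set $\Omega$ with $|\Omega|\ge2$. In this section $\Phi(V)$ is the simplex of laws on $\Omega^V$, and $g^*$ is the pushforward under $f\mapsto f\circ g$. We extend $g^*$ linearly to signed measures. The nondegenerate laws are the *positive* ones, which give every point positive mass. We take $u_V$ to be the uniform law.

Fix also $m\ge1$. A *labelled law* is a triple $(V,\mu,\lambda)$ with $\mu$ positive and $\lambda:V\to[m]$. Embeddings of labelled laws must preserve labels. Product laws give joint embeddings.

**Lemma 3.1.** *Labelled laws have EPPA.*

*Proof.* Given $(V,\mu,\lambda)$, write $\mu=\mu_0^\varepsilon$ with $\mu_0$ positive. The $\mu$-stationary laws on $\Omega^V$ form a rational polytope containing $\mu_0$. So $\mu_0=\sum_{j\in J}w_j\theta_j$ is a finite convex combination of rational $\mu$-stationary laws. Let $N$ be a common denominator of the $\theta_j$.

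Give each point $(j,n)$ of $S=J\times[N]$ probability $w_j/N$. Choose functions $X_v:S\to\Omega$ such that $(X_v)_{v\in V}$ has empirical distribution $\theta_j$ on each block $\{j\}\times[N]$.

Let $C=\Omega^S\times[m]$, labelled by the second coordinate. The first coordinates of its elements are random variables on $S$. Equip $C$ with the $\varepsilon$-smoothing of their joint law. The map $v\mapsto(X_v,\lambda(v))$ is injective because $\mu_0$ is positive, and it is an embedding.

Every permutation of $S$ that preserves each block induces an automorphism of $C$. If $p$ is a partial automorphism of $(V,\mu,\lambda)$, then $(X_v)_{v\in U_p}$ and $(X_{p(v)})_{v\in U_p}$ have the same empirical distribution on each block. Hence one of these automorphisms extends $p$. ∎

We use two published results.

- **Box theorem** [E]. For $q>0$, positive integers $k,l$, and all large $n$, every subset of $[n]^k$ of density at least $q$ contains a product of $k$ sets of size $l$.
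- **Hypergraph removal** [G, NRS, RS]. For $t\ge2$ and $q>0$ there is $c>0$ with the following property. A $t$-partite $(t-1)$-uniform hypergraph with parts of size $n$ and at least $qn^{t-1}$ edge-disjoint simplices has at least $cn^t$ simplices. Here a simplex is a transversal $t$-set all of whose $(t-1)$-subsets are edges. The case $t=2$ is trivial.

The next lemma is the standard consequence of removal used for corners; compare [So].

**Lemma 3.2.** *Let $T$ be finite and nonempty, and let $q>0$. For large $d$, put $Z=\mathbb F_2^d$ and $\Delta=\{i\in Z^T:\sum_v i_v=0\}$. Suppose that $E=\bigcap_{v\in T}E_v\subseteq Z^T$, where membership in $E_v$ does not depend on the coordinate $i_v$. If $|E\cap\Delta|\ge q|\Delta|$, then $E\not\subseteq\Delta$.*

*Proof.* Put $t=|T|$ and $n=|Z|$. If $t=1$, then $E=Z$. Otherwise $E$ is the set of simplices of the hypergraph whose edges are obtained from the sets $E_v$ by deleting coordinate $v$. The points of $E\cap\Delta$ are edge-disjoint simplices. So $|E|\ge cn^t>n^{t-1}=|\Delta|$. ∎

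**Proposition 3.3.** *Let $A=(I,\nu,\mathrm{incl})$, where $I\subseteq[m]$, and $B=(V,\mu,\lambda)$ be labelled laws. For every $r$ there is a labelled law $C$ with $C\to(B)^A_r$.*

*Proof.* Put $P=\mathrm{Emb}(A,B)$. We may assume $P\neq\emptyset$. Call an $r$-colouring of $\mathrm{Emb}(A,D)$ *bad* if no embedding $e:B\to D$ makes $eP$ monochromatic. Suppose that every labelled law $D$ has a bad colouring.

**Step 1: a consistent random bad colouring.** We claim that there are probability measures $\mathbb P_D$ on the bad colourings of $D$, for all $D$, such that pulling back colourings along any embedding $D\to D'$ sends $\mathbb P_{D'}$ to $\mathbb P_D$.

By compactness it suffices to treat finitely many $D$. Embed them by maps $j_D$ in one labelled law, and let $C$ be an EPPA witness for that law. Take a bad colouring $\chi$ of $C$ and a uniformly random $\gamma\in\mathrm{Aut}(C)$. Let $\mathbb P_D$ be the law of the bad colouring $\alpha\mapsto\chi(\gamma j_D\alpha)$. For an embedding $e:D\to D'$ we have $j_{D'}e=\gamma_0j_D$ for some $\gamma_0\in\mathrm{Aut}(C)$. This gives consistency and proves the claim.

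Choose a colour, red, that $\mathrm{id}_A$ receives with $\mathbb P_A$-probability $q_0>0$. By consistency, every embedding of $A$ into any $D$ is red with probability $q_0$.

Let $\mathcal L$ be the convex set of positive laws $\theta$ on $\Omega^V$ such that $\alpha^*\theta=\nu$ for all $\alpha\in P$. Call $\theta\in\mathcal L$ *good* if
$$\mathbb P_{(V,\theta,\lambda)}(\text{every }\alpha\in P\text{ is red})>0.$$
We shall prove that $\mu$ is good. This contradicts the fact that $\mathbb P_B$ is supported on bad colourings.

**Step 2: some law is good.** Extend $\nu$ to a positive law on $\Omega^{[m]}$, and write this extension as $\nu_0^\varepsilon$. For large $n$, let $\pi:[m]\times[n]\to[m]$ be the projection and put
$$D=([m]\times[n],(\pi^*\nu_0)^\varepsilon,\pi).$$
Each $i\in[n]^I$ gives an embedding $a\mapsto(a,i_a)$ of $A$ into $D$. The expected density of the red indices $i$ is $q_0$. With positive probability their density is therefore at least $q_0$, and then they contain a box with sides of size $|V|$. In that event there is a label-preserving injection $e:V\to[m]\times[n]$ such that $eP$ is red.

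There are finitely many such injections, so one of them works with positive probability. Each of them pulls the law of $D$ back to $\theta_0=(\lambda^*\nu_0)^\varepsilon\in\mathcal L$. Hence $\theta_0$ is good.

**Step 3: the directions in $\mathcal L$.** Fix an element $0\in\Omega$. For $y\in\Omega^V$ put $T(y)=\{v:y_v\ne0\}$ and
$$h_y=\bigotimes_{v\in T(y)}(\delta_{y_v}-\delta_0)\otimes\bigotimes_{v\notin T(y)}\delta_0 .$$
These signed measures form a basis of $\mathbb R^{\Omega^V}$. For $\alpha\in P$, the map $\alpha^*$ kills $h_y$ when $T(y)\not\subseteq\alpha(I)$. It sends the remaining $h_y$ bijectively onto the analogous basis of $\mathbb R^{\Omega^I}$.

Call $y$ *free* if $T(y)\not\subseteq\alpha(I)$ for every $\alpha\in P$. The common kernel of the maps $\alpha^*$ is then spanned by the $h_y$ with $y$ free. In particular, $\mu-\theta_0$ lies in their span.

**Step 4: if $\theta$ is good, $y$ is free and $0<2|s|<\min\theta$, then $\theta'=\theta+sh_y$ is good.** Here $\min\theta$ is the least mass of a point. Clearly $\theta'\in\mathcal L$.

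Put $T=T(y)$ and $t=|T|\ge1$. Let $q>0$ be the probability in the definition of goodness of $\theta$, and take $Z$ and $\Delta$ from Lemma 3.2. Identify the support $Q$ of $h_y$ with $\mathbb F_2^T$, letting the bit $1$ at $v$ stand for $y_v$. For one of the two parity classes $Q_c=\{b:\sum_vb_v=c\}$ we have
$$sh_y=|s|\,(1_Q-2\cdot1_{Q_c}).$$

Let $W=(V\setminus T)\sqcup(T\times Z)$, with projection $\pi:W\to V$. For $i\in Z^T$ let $\sigma_i:V\to W$ be the section sending each $v\in T$ to $(v,i_v)$.

Define a law $\kappa$ on $\Omega^W$ as follows. Choose $b\in Q_c$ and $\xi\in Z$ uniformly and independently. Give $(v,z)$ the value $y_v$ if $b_v+\xi\cdot z=1$, and the value $0$ otherwise. Give every point of $V\setminus T$ the value $0$. Conditionally on $\xi$, the vector $(b_v+\xi\cdot i_v)_{v\in T}$ is uniform on the parity class $c+\xi\cdot\sum_v i_v$. Therefore
$$\sigma_i^*\kappa=\begin{cases}2^{1-t}\,1_{Q_c},&i\in\Delta,\\ 2^{-t}\,1_Q,&i\notin\Delta.\end{cases}$$

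Choose $\eta>0$ such that $\rho=\theta-2|s|1_{Q_c}-\eta u_V$ is nonnegative. Then
$$\zeta=\pi^*\rho+\eta u_W+2^t|s|\,\kappa$$
is a positive law on $\Omega^W$, and
$$\sigma_i^*\zeta=\theta\quad(i\in\Delta),\qquad\qquad\sigma_i^*\zeta=\theta'\quad(i\notin\Delta).$$
Put $D=(W,\zeta,\lambda\pi)$. For every $i\in Z^T$ and $\alpha\in P$, the map $\sigma_i\alpha$ is an embedding $A\to D$.

For a colouring drawn from $\mathbb P_D$ and $v\in T$, let
$$E_v=\{i\in Z^T:\ \sigma_i\alpha\text{ is red for every }\alpha\in P\text{ with }v\notin\alpha(I)\}.$$
Membership in $E_v$ does not depend on $i_v$. Since $y$ is free, $E=\bigcap_vE_v$ is exactly the set of $i$ for which all of $\sigma_iP$ is red.

Each $i\in\Delta$ lies in $E$ with probability $q$. So with positive probability $|E\cap\Delta|\ge q|\Delta|$, and then $E\not\subseteq\Delta$ by Lemma 3.2. Hence some fixed $i\notin\Delta$ lies in $E$ with positive probability. Consistency along $\sigma_i$ shows that $\theta'$ is good.

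**Step 5: reaching $\mu$.** Write $\mu-\theta_0=\sum_{j=1}^kc_jh_{y_j}$ with each $y_j$ free and each $c_j\neq 0$. Starting at $\theta_0$, add the terms $c_jh_{y_j}/N$ for $j=1,\dots,k$ in turn, and do this $N$ times.

Every intermediate point is within $\sum_j|c_j|/N$, in the supremum norm, of the segment $[\theta_0,\mu]$. All point masses are bounded away from $0$ on this segment. So for large $N$, Step 4 applies at every stage. Thus $\mu$ is good, a contradiction. ∎

**Theorem 3.4.** *Ordered positive laws over $\Omega$ form a Ramsey class.*

*Proof.* Let $A$ and $B$ be ordered positive laws on $k\le l$ points. By Ramsey's theorem, choose $m$ such that every $r$-colouring of the $k$-subsets of $[m]$ has a homogeneous $l$-set.

For each $l$-set $J\subseteq[m]$, let $B^J$ be $B$ labelled increasingly by $J$. Let $C_0$ be a labelled law containing every $B^J$. Enumerate the $k$-subsets of $[m]$ as $I_1,\dots,I_N$, and let $A_j$ be $A$ labelled increasingly by $I_j$. By Proposition 3.3 choose successively $C_j\to(C_{j-1})^{A_j}_r$. Order $C_N$ so that labels are nondecreasing.

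Colour the increasing embeddings $A\to C_N$ with $r$ colours. These include all embeddings of each labelled law $A_j$. Working backwards from $j=N$, we find a labelled copy of $C_0$ in which, for each $j$, all embeddings of $A_j$ have a single colour $c(I_j)$. Take an $l$-set $J$ that is homogeneous for $c$. The corresponding copy of $B^J$ is an increasing monochromatic copy of $B$. ∎

## 4. The equivalence of (a)–(d)

Let $\Phi$ be any convex class. A hereditary Ramsey class of ordered structures with joint embedding has amalgamation [KPT, Section 3]. So **(a)⇔(b)** follows from [KPT, Theorem 4.8].

For **(c)⇒(d)**, let $(\Omega,\omega)$ be an EPPA witness for $(V,x)$. Let $f$ be the restriction to $V$ of a uniformly random automorphism of it. Then $f$ is $x$-stationary and $f^*\omega=x$.

### Balance implies the Ramsey property and EPPA

For a configuration $(\Omega,\omega)$ and a law $\mu$ on $\Omega^V$, put
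$$\beta_\omega(\mu)=\sum_{f\in\Omega^V}\mu(f)\,f^*\omega\in\Phi(V).$$
The map $\beta_\omega$ is affine, and $g^*\beta_\omega(\mu)=\beta_\omega(g^*\mu)$ for all $g:U\to V$. By (C3), finitely many points of $L(x)$ can be represented over a single $(\Omega,\omega)$ with $|\Omega|\ge2$. In particular, $L(x)$ is convex.

**Lemma 4.1.** *If $\Phi$ is balanced and $(V,x)\in\mathcal K_{\mathbb R}$, then $x=\beta_\omega(\mu)$ for some configuration $(\Omega,\omega)$ with $|\Omega|\ge2$ and some positive $x$-stationary law $\mu$.*

*Proof.* The set $Y=\{y\in\Phi(V):\Pi(y)\supseteq\Pi(x)\}$ is the intersection of $\Phi(V)$ with a rational affine subspace through the interior point $x$. So $x$ is in the relative interior of $Y$, and the rational nondegenerate points are dense in $Y$. Each such point $y$ lies in $\overline{L(y)}\subseteq\overline{L(x)}$. Also $L(x)\subseteq Y$. Thus $L(x)$ and $Y$ have the same closure, and hence the same relative interior.

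Choose finitely many points of $L(x)$ whose convex hull is a neighbourhood of $x$ in $Y$. Represent them over one $(\Omega,\omega)$, and let $R$ be the polytope of $x$-stationary laws on $\Omega^V$. Then $x$ is in the relative interior of $\beta_\omega(R)$. So $x=\beta_\omega(\mu)$ for some $\mu$ in the relative interior of $R$. Since $R$ contains the uniform law, $\mu$ is positive. ∎

**Proof of (d)⇒(a), (c), and the assertions about $\mathcal K_{\mathbb R}$.** Let $A=(U,x)$ and $B=(V,y)$ be ordered nondegenerate configurations, with $A$ embedding in $B$. Write $y=y_0^\varepsilon$ with $y_0$ nondegenerate, and write $y_0=\beta_\omega(\mu)$ as in Lemma 4.1.

Any two embeddings $A\to B$ differ by an element of $\Pi(y)=\Pi(y_0)$. By stationarity, they all pull $\mu$ back to the same positive law $\nu$. Theorem 3.4 gives an ordered positive law $(W,\zeta)$ with
$$(W,\zeta)\to\big((V,\mu)\big)^{(U,\nu)}_r .$$
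Put $z=\beta_\omega(\zeta)^\varepsilon$, which is nondegenerate. Every embedding of $(V,\mu)$ into $(W,\zeta)$ is an embedding of $B$ into $(W,z)$. The same holds for $(U,\nu)$ and $A$. Hence $(W,z)\to(B)^A_r$.

For EPPA, let $(W,\zeta)$ instead be an EPPA witness for $(V,\mu)$, given by Lemma 3.1 with $m=1$. Every partial automorphism of $(V,y)$ is one of $(V,\mu)$, and every automorphism of $(W,\zeta)$ is one of $(W,z)$. So $(W,z)$ is an EPPA witness for $(V,y)$.

If $y$ is rational, the embeddings and automorphisms just used impose finitely many rational affine equations on $z$. By (R) we may take $z$ rational. ∎

### The Ramsey property implies balance

Fix $(V,x)\in\mathcal K$ and write $\Pi=\Pi(x)$. For a family $g=(g_p)_{p\in\Pi}$ of functions $g_p:\Omega^{U_p}\to\mathbb R$, put
$$\partial g(f)=\sum_{p\in\Pi}\big(g_p(f|_{U_p})-g_p(f\circ p)\big),\qquad f\in\Omega^V .$$
A law on $\Omega^V$ is $x$-stationary exactly when every $\partial g$ has mean zero under it.

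**Lemma 4.2.** *Suppose $x\notin\overline{L(x)}$. Then there are affine functions $\ell,\ell^+$ on $\Phi(V)$, with $\ell(x)=1$, such that every configuration $(\Omega,\omega)$ admits a family $g$ with*
$$\ell(f^*\omega)\le\partial g(f)\le\ell^+(f^*\omega)\qquad\text{for all }f\in\Omega^V.$$

*Proof.* By separation, choose an affine $\ell$ with $\ell(x)=1$ and $\ell\le0$ on $L(x)$. Linear programming duality gives
$$\min_g\max_f\big(\ell(f^*\omega)-\partial g(f)\big)=\max_{\mu\ x\text{-stationary}}\ell(\beta_\omega(\mu))\le0 .$$
A minimizing $g$ satisfies the lower bound.

If $s$ is uniform in $V^V$, then $f\circ s$ has independent, identically distributed coordinates, so it is $x$-stationary. Thus $\sum_s\partial g(fs)=0$. Applying the lower bound to the terms with $s\ne\mathrm{id}$ gives the upper bound, with $\ell^+(y)=-\sum_{s\ne\mathrm{id}}\ell(s^*y)$. ∎

**Proof of (a)⇒(d).** Suppose $x\notin\overline{L(x)}$. Put $n=|V|$, $K=\max(1,\ell^+(x))$ and $N=n!\,(K+1)$. Partition $\mathbb R/N\mathbb Z$ into finitely many arcs of length less than $1/|\Pi|$. These arcs will be the colours.

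Choose $B\in\mathcal K^<$ with an embedding $e_\prec:(V,x,\prec)\to B$ for each linear order $\prec$ on $V$. Apply the Ramsey property successively, once for each $p\in\Pi$ and each ordering of $(U_p,x|_{U_p})$. This gives $(\Omega,\omega,<)$ in which any colourings of the embeddings of these ordered structures are simultaneously monochromatic on some copy of $B$.

Take $g$ from Lemma 4.2. For each $p$, colour a map $\alpha:U_p\to\Omega$ by the arc containing $g_p(\alpha)$ modulo $N$. Identify $B$ with a simultaneously monochromatic copy, and put $\Sigma=\sum_\prec\partial g(e_\prec)$.

Fix $p$. As $\prec$ varies, each order on $U_p$ is induced equally often by $e_\prec|_{U_p}$ and by $e_\prec\circ p$. The $n!$ positive and $n!$ negative terms of $\Sigma$ involving $g_p$ can therefore be paired off within arcs. Summing over $p$, we see that $\Sigma$ is at distance less than $n!$ from $N\mathbb Z$. But Lemma 4.2 gives $n!\le\Sigma\le n!K=N-n!$, a contradiction. ∎

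## 5. The universal minimal flow

Assume (a)–(d). By [KPT, Proposition 5.2], $\mathcal K$ is a Fraïssé class, and the limit of $\mathcal K^<$ has the form $(F,<)$ with $F$ the limit of $\mathcal K$. Put $G=\mathrm{Aut}(F)$. The orbits $F_t$ are indexed by the one-point types $t$.

Fix an ordering of the set of orbits. Let $X\subseteq\mathrm{LO}(F)$ consist of the orders in which the orbits are intervals arranged in that way. Then $X\cong\prod_t\mathrm{LO}(F_t)$ as a $G$-flow. By [KPT, Theorem 7.5(i)], it suffices to prove that $X$ is minimal.

By (b), every subflow of $X$ contains an order $\prec$ fixed by $\mathrm{Aut}(F,<)$. Fix $t$. For $a<b$ in $F_t$, whether $a\prec b$ depends only on the type $\sigma\in\Phi^\circ([2])$ of $(a,b)$. We show that the answer is the same for any two such types $\sigma_1,\sigma_2$.

Write $\sigma_i=\rho_i^\varepsilon$, with $\rho_i$ nondegenerate and a common $\varepsilon$. All one-point restrictions of $\rho_1$ and $\rho_2$ equal the point $t_0$ determined by $t_0^\varepsilon=t$. By EPPA for $\mathcal K_{\mathbb R}$, some finite extension of $([2],\rho_i)$ has an automorphism $\gamma_i$ sending $1$ to $2$. Let $n_i$ be the order of $\gamma_i$. Pull this extension back along the map $j\mapsto\gamma_i^j(1)$ on $\{0,\dots,n_i\}$, and smooth by $\varepsilon$.

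The result is a nondegenerate configuration in which every consecutive pair has type $\sigma_i$. The pair $(0,n_i)$ has type $(c^*t_0)^\varepsilon$, where $c:[2]\to[1]$ is the constant map. This type is the same for $i=1,2$. By (R), there are two *rational* nondegenerate configurations with consecutive types $\sigma_1$ and $\sigma_2$ respectively, and with a common type $\tau$ for the end pair.

Embed both increasingly in $(F,<)$. By transitivity, $\prec$ agrees with $<$ on type $\sigma_i$ if and only if it agrees with $<$ on type $\tau$. Thus on each $F_t$, the order $\prec$ is either $<$ or its reverse.

Any finite subset of $F$, with any prescribed order, can be mapped increasingly into $(F,<)$ by an element of $G$. It follows that the $G$-orbit of $\prec$ is dense in $X$. So $X$ is minimal and is the universal minimal flow.

Independent uniform random orders on the sets $F_t$ give an invariant measure on $X$. Hence $G$ is amenable, and (e) holds.

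## 6. Amenability

Keep the notation $(V,x)$, $\Pi$ and $\partial$ of Section 4.

**Lemma 6.1.** *There is a constant $c=c(V,\Pi)$ such that, for every finite $\Omega$ and every family $g$, some family $g'$ satisfies $\partial g'=\partial g$ and $\|g'\|_\infty\le c\|\partial g\|_\infty$.*

*Proof.* For $|\Omega|\le|V|+1$ this is finite-dimensional linear algebra. Let $c_0$ be a constant that works for these sizes.

In general, fix $0\in\Omega$. For $W\subseteq\Omega\setminus\{0\}$, let $r_W:\Omega\to W\cup\{0\}$ fix $W$ and send everything else to $0$. For a function $\varphi$ on $\Omega^U$ put
$$\varphi^W(f)=\sum_{W'\subseteq W}(-1)^{|W\setminus W'|}\varphi(r_{W'}\circ f).$$
Möbius inversion gives $\varphi=\sum_W\varphi^W$. We have $\varphi^W(f)=0$ unless $W\subseteq f(U)$. The definition of $\varphi^W$ uses only the values of $\varphi$ on $(W\cup\{0\})^U$, and the operation $\varphi\mapsto\varphi^W$ commutes with $\partial$.

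For $|W|\le|V|$, choose a family $k_W$ over the alphabet $W\cup\{0\}$ such that $\partial k_W=\partial g$ there and $\|k_W\|_\infty\le c_0\|\partial g\|_\infty$. Put $g'=\sum_{|W|\le|V|}(k_W)^W$. Then $\partial g'=\sum_W(\partial g)^W=\partial g$. At any argument at most $2^{|V|}$ summands of $g'$ are nonzero, so $c=4^{|V|}c_0$ works. ∎

**Lemma 6.2.** *Let $H\le\mathrm{Sym}(M)$ be amenable. Suppose that each map $f:U\to M$, with $U$ finite, is assigned a point $\tau(f)\in\Phi(U)$ such that $\tau(fs)=s^*\tau(f)$ for all $s:U'\to U$, and $\tau(hf)=\tau(f)$ for all $h\in H$. Suppose also that $\Phi(V)$ is bounded and $x\notin\overline{L(x)}$. Then, with $\ell$ as in Lemma 4.2, there are $H$-invariant functions $g_p:M^{U_p}\to\mathbb R$ such that*
$$\ell(\tau(f))\le\partial g(f)\qquad\text{for all }f\in M^V.\tag{1}$$

*Proof.* For each finite $\Omega\subseteq M$, apply Lemma 4.2 to $\omega=\tau(\mathrm{incl})$. The functions $\ell$ and $\ell^+$ are bounded on $\Phi(V)$. So Lemma 6.1 gives a solution of (1) on $\Omega^V$ that is bounded by a constant $K$ independent of $\Omega$.

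By compactness, (1) has a solution on $M^V$ bounded by $K$. Such solutions form a compact convex set in the product topology, on which $H$ acts continuously and affinely. By amenability there is a fixed point. ∎

**Proof of (e)⇒(d) for bounded $\Phi$.** Take $M=F$ and $H=\mathrm{Aut}(F)$. Let $\tau(f)$ be the pullback along $f$ of the configuration on its image. Suppose $x\notin\overline{L(x)}$, take $g$ from Lemma 6.2, and let $f$ embed $(V,x)$ in $F$.

By homogeneity, $f|_{U_p}$ and $f\circ p$ lie in the same $H$-orbit for every $p\in\Pi$. So $\partial g(f)=0$, whereas $\ell(\tau(f))=1$. This contradicts (1) and completes the proof of Theorem 1. ∎

**Proof of Theorem 3.** By Theorem 1, it suffices to show that $H$ is amenable if and only if $\Phi_H$ is balanced.

Suppose that $H$ is amenable and $x\notin\overline{L(x)}$. Apply Lemma 6.2, with $\tau(f)$ the point mass at the orbit of $f$. Take a finitely supported random $f\in M^V$ whose orbit has law $x$. For $p\in\Pi$, the orbits of $f|_{U_p}$ and $f\circ p$ have the same law. Taking expectations in (1) gives $1\le0$, a contradiction.

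Conversely, suppose that $\Phi_H$ is balanced. Fix a point $z$ of an $H$-flow, finitely many continuous functions $\varphi_j$ on the flow with $|\varphi_j|\le1$, finitely many $h_i\in H$, and $0<\varepsilon<1$. Choose a finite nonempty $U\subseteq M$ whose pointwise stabilizer changes each $\varphi_j$ by at most $\varepsilon$, uniformly. Then, for $k\in H$, the value $\varphi_j(k^{-1}z)$ is determined to within $\varepsilon$ by $k|_U$.

Put $V=U\cup\bigcup_ih_i^{-1}U$. Let $x$ be the $\varepsilon$-smoothing of the point mass at the orbit of the inclusion $V\to M$. Each $h_i^{-1}|_U$ belongs to $\Pi(x)$.

Write $x=\beta_\omega(\mu)$ by Lemma 4.1. Take $f$ with law $\mu$. Independently, take a finitely supported random $\psi\in M^\Omega$ whose orbit has law $\omega$. Then $\psi f$ is $x$-stationary and its orbit has law $x$. So with probability at least $1-\varepsilon$ we have $\psi f=k|_V$ for some $k\in H$. Choose such a $k$ when it exists, and put $k=1$ otherwise.

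The laws of $k|_U$ and $(kh_i^{-1})|_U$ are then within $2\varepsilon$ in total variation. Hence
$$\big|\mathbb E\,\varphi_j(h_ik^{-1}z)-\mathbb E\,\varphi_j(k^{-1}z)\big|\le6\varepsilon .$$
Let the finite sets of functions and group elements grow, and let $\varepsilon\to0$. A weak\* cluster point of the laws of $k^{-1}z$ is an invariant probability measure on the flow. ∎

## 7. Euclidean spaces

Consider the three convex classes obtained by recording:

- the squared distances of maps $V\to\ell_2$;
- the squared distances of maps from $V$ to the unit sphere of $\ell_2$;
- the Gram matrices of maps from $V$ to complex Hilbert space.

Pass to Gram matrices, relative to a base point in the first case. The three sets become the real positive semidefinite matrices, those with unit diagonal, and the Hermitian positive semidefinite matrices. So they are convex, and (C1)–(C3) hold. Nondegeneracy means affine independence in the first case and linear independence in the other two.

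**Lemma 7.1.** *All three classes are balanced.*

*Proof.* Realize a nondegenerate $(V,x)$ by points $a_v$ of a finite-dimensional Hilbert space. In the first case, put the circumcentre of the simplex at the origin. Every $p\in\Pi(x)$ then preserves inner products. It therefore extends to an element of the compact orthogonal or unitary group of the space.

Let $\gamma$ be a Haar-random element of this group. The random map $v\mapsto\gamma a_v$ is $x$-stationary. Let $\rho$ be a Borel map from the union of the orbits of the $a_v$ to a finite subset $\Omega$ of that union, moving each point by at most $\eta$. Let $\omega$ be the configuration on $\Omega$.

The random map $f(v)=\rho(\gamma a_v)$ is still $x$-stationary, and $f^*\omega$ is always within $O(\eta)$ of $x$. Hence $x\in\overline{L(x)}$. ∎

**Proof of Theorem 2(1).** Theorem 1 gives the Ramsey property and EPPA for unrestricted distances. Suppose $A$ and $B$ have distances in a dense set $S$, and take $C\to(B)^A_r$. Nondegeneracy is an open condition on the distances. So we may move the distances of $C$ that are not in $S$ into $S$, keeping the others fixed. All embeddings of $A$ and $B$ survive, and therefore so does the arrow. ∎

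**Proof of Theorem 2(2).** There is only one one-point type. By Theorem 1, $G=\mathrm{Aut}(F)$ is amenable and its universal minimal flow is $\mathrm{LO}(F)$.

For the measures we use random projections, an idea that [AKL] attribute to Schulman. Let $(X_a)_{a\in F}$ be a centred Gaussian process with $\mathbb E(X_a-X_b)^2=d(a,b)^2$. Let $(\xi_a)_{a\in F}$ be independent standard Gaussians, independent of $X$. For $s\ge0$, order $F$ by the values of
$$Y_a=X_a+\sqrt s\,\xi_a .$$
Almost surely there are no ties. The joint law of the increments of $Y$ depends only on distances. So the resulting law $m_s$ on $\mathrm{LO}(F)$ is $G$-invariant.

Choose $a,b,c\in F$ with $d(a,b)=d(b,c)=1$ and $d(a,c)=\sqrt2$. The Gaussians $Y_a-Y_b$ and $Y_c-Y_b$ have correlation $s/(1+2s)$. Therefore
$$m_s(b\text{ lies between }a\text{ and }c)=\frac1\pi\arccos\frac{s}{1+2s}.$$
So the measures $m_s$ are pairwise distinct.

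To prove ergodicity, let $U\subseteq F$ be finite. Place two copies of $U$ in orthogonal subspaces, with their circumcentres at the origin. Translate one copy by a nonzero vector orthogonal to both subspaces, chosen so that the common squared distance between points of different copies is rational. The union is affinely independent.

Hence there is $g\in G$ such that $gU\cap U=\emptyset$ and all distances between $U$ and $gU$ are equal. The increments of $Y$ within $U$ are then uncorrelated with those within $gU$. So the random orders on $U$ and $gU$ are independent. Approximating an invariant event $E$ by events that depend on finite sets $U$ gives $m_s(E)=m_s(E)^2$. ∎

We finish with the deduction asked for in [KPT, Section 11(B)]. The conclusions are due to Gromov–Milman [GM] and Pestov [P].

**Corollary 7.2.** *The unitary group and the affine isometry group of separable infinite-dimensional Hilbert space are extremely amenable in the topology of pointwise convergence.*

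*Proof.* Use the third class for the unitary group and the first for the isometry group. In the latter case, read "span" as "affine span". Realize the ordered limit $(F,<)$ in a Hilbert space $\mathcal H$ with dense span. The extremely amenable group $\mathrm{Aut}(F,<)$ maps continuously into the group in question. By [KPT, Lemma 6.18], it suffices to show that its image is dense.

Fix an element $w$ of that group, distinct points $a_1,\dots,a_n\in F$, and $\eta>0$. Choose a finite $F_0\subseteq F$ and points $y_i$ in its span with $\|y_i-wa_i\|<\eta$. In a space orthogonal to $\mathcal H$, take a linearly independent copy $(e_i)$ of the configuration $(a_i)$. Put
$$b_i=\sqrt{1-\delta^2}\,wa_i+\delta e_i .$$
Then $(b_i)$ is a copy of $(a_i)$, and $F_0\cup\{b_1,\dots,b_n\}$ is nondegenerate. For small $\delta>0$ we also have $\|b_i-y_i\|<\eta$.

These properties survive a small perturbation that makes the data between $F_0$ and the $b_i$ rational. Extend the order of $F_0$ so that the $b_i$ are ordered like the $a_i$. By the extension property, we may realize the $b_i$ in $(F,<)$ over $F_0$. Homogeneity then gives $g\in\mathrm{Aut}(F,<)$ with $ga_i=b_i$, and $\|ga_i-wa_i\|<2\eta$ for all $i$. ∎

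## References

- **[AKL]** O. Angel, A. S. Kechris, R. Lyons, *Random orderings and unique ergodicity of automorphism groups*, J. Eur. Math. Soc. 16 (2014).
- **[BHJN]** S. Brenner, J. Hubička, C. Jahel, J. Nešetřil, *Parity obstructions to precompact Ramsey expansions*, arXiv:2611.38698.
- **[E]** P. Erdős, *On extremal problems of graphs and generalized graphs*, Israel J. Math. 2 (1964).
- **[EGM]** P. Erdős, R. L. Graham, P. Montgomery, B. L. Rothschild, J. Spencer, E. G. Straus, *Euclidean Ramsey theorems I*, J. Combin. Theory Ser. A 14 (1973).
- **[FR]** P. Frankl, V. Rödl, *A partition property of simplices in Euclidean space*, J. Amer. Math. Soc. 3 (1990).
- **[G]** W. T. Gowers, *Hypergraph regularity and the multidimensional Szemerédi theorem*, Ann. of Math. 166 (2007).
- **[GM]** M. Gromov, V. D. Milman, *A topological application of the isoperimetric inequality*, Amer. J. Math. 105 (1983).
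- **[HK]** J. Hubička, M. Konečný, *Twenty years of Nešetřil's classification programme of Ramsey classes*, arXiv:2501.17293.
- **[HN]** J. Hubička, J. Nešetřil, *All those Ramsey classes*, Adv. Math. 356 (2019).
- **[Hr]** E. Hrushovski, *Stable group theory and approximate subgroups*, J. Amer. Math. Soc. 25 (2012).
- **[Hu]** J. Hubička, *Structural Ramsey theory and the extension property for partial automorphisms*, arXiv:2010.05041.
- **[JT]** C. Jahel, T. Tsankov, *Invariant measures on products and on the space of linear orders*, arXiv:2007.00281.
- **[KPT]** A. S. Kechris, V. G. Pestov, S. Todorcevic, *Fraïssé limits, Ramsey theory, and topological dynamics of automorphism groups*, Geom. Funct. Anal. 15 (2005). We follow the published numbering.
- **[KST]** A. S. Kechris, M. Sokić, S. Todorcevic, *Ramsey properties of finite measure algebras and topological dynamics of the group of measure preserving automorphisms*, Contemp. Math. 690 (2017).
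- **[Mo]** J. T. Moore, *Amenability and Ramsey theory*, Fund. Math. 220 (2013).
- **[MR]** J. Matoušek, V. Rödl, *On Ramsey sets in spheres*, J. Combin. Theory Ser. A 70 (1995).
- **[N1]** L. Nguyen Van Thé, *Structural Ramsey theory of metric spaces and topological dynamics of isometry groups*, Mem. Amer. Math. Soc. 206 (2010).
- **[N2]** L. Nguyen Van Thé, *More on the Kechris–Pestov–Todorcevic correspondence: precompact expansions*, Fund. Math. 222 (2013).
- **[NR]** J. Nešetřil, V. Rödl, *The partite construction and Ramsey set systems*, Discrete Math. 75 (1989).
- **[NRS]** B. Nagle, V. Rödl, M. Schacht, *The counting lemma for regular k-uniform hypergraphs*, Random Structures Algorithms 28 (2006).
- **[OA]** OpenAI, *A classification of finite Euclidean Ramsey configurations*, preprint (2026), github.com/openai/math.
- **[P]** V. Pestov, *Ramsey–Milman phenomenon, Urysohn metric spaces, and extremely amenable groups*, Israel J. Math. 127 (2002).
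- **[Ro]** R. T. Rockafellar, *Convex Analysis*, Princeton University Press, 1970.
- **[RS]** V. Rödl, J. Skokan, *Applications of the regularity lemma for uniform hypergraphs*, Random Structures Algorithms 28 (2006).
- **[So]** J. Solymosi, *A note on a question of Erdős and Graham*, Combin. Probab. Comput. 13 (2004).
- **[Z]** A. Zucker, *Topological dynamics of automorphism groups, ultrafilter combinatorics, and the generic point problem*, Trans. Amer. Math. Soc. 368 (2016).
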